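# Fuglede–Kadison determinants, Rokhlin entropy and Bernoulli shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deninger and Schmidt proved that an expansive principal algebraic action $X_f$ of a residually finite amenable group has entropy $\log\det f$. Li–Thom and Hayes extended this formula to all injective $f$ over amenable and sofic groups. We prove two versions of the formula that do not use soficity. First, the Rokhlin entropy of $X_f$, stabilised by Bernoulli shifts, equals $\log\det f$ for every injective $f$, over every group for which this is true when $f=2$. Second, over every countably infinite group and for every lopsided $f$, the product of $X_f$ with a Bernoulli shift of base entropy $t>0$ is isomorphic to the Bernoulli shift of base entropy $t+\log\det f$. We also show that every expansive principal action of a torsion-free amenable group is Bernoulli.

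## 1. Introduction

Throughout, $\Gamma$ is a countably infinite group with identity $e$, and $\mathbb T=\mathbb R/\mathbb Z$. A matrix $f=\sum_s f_s s\in M_n(\mathbb Z\Gamma)$ acts on $(\mathbb R^n)^\Gamma$ and $(\mathbb T^n)^\Gamma$ by $(fx)_\gamma=\sum_s f_sx_{\gamma s}$. The group $\Gamma$ acts by the left shift on
$$X_f=\{x\in(\mathbb T^n)^\Gamma: fx=0\}.$$
Unless another measure is named, $X_f$ carries its Haar measure $\mu_f$.

Call $f$ *injective* if it is injective on $\ell^2(\Gamma)^n$. Let $\operatorname{Tr}$ be the von Neumann trace, with $\operatorname{Tr}1=n$, and let $\varrho_f$ be the spectral measure of $|f|$ with respect to it. The Fuglede–Kadison determinant [FK] is given by $\log\det f=\int\log\lambda\,d\varrho_f(\lambda)$. An element $f\in\mathbb Z\Gamma$ is *lopsided* if $|f_{s_0}|>\sum_{s\ne s_0}|f_s|$ for some $s_0$.

Let $B_t$ be a Bernoulli shift over $\Gamma$ with base entropy $t\in[0,\infty)$. By Seward [S3] it is unique up to isomorphism, so $B_s\times B_t\cong B_{s+t}$.

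### Previous results

**Entropy.** Following Deninger [De], Deninger and Schmidt [DS] showed that $X_f$ is expansive exactly when $f$ is invertible in $\ell^1(\Gamma)$. They showed that its entropy is then $\log\det f$ if $\Gamma$ is amenable and residually finite. After work of Bowen [B1], Kerr–Li [KL] and Li [Li], the formula was proved for all injective $f$ by Li–Thom [LT] for amenable groups, and by Hayes [H1] for sofic groups and sofic entropy. Hayes's theorem is the most general version I know; see the recent review in [DT, §2].

Sofic entropy is a lower bound for Rokhlin entropy, which is defined for all groups. Bowen [B4, §3.4.3] asks whether the Rokhlin entropy of $X_f$ is $\log\det f$. For matrices some hypothesis on $\Gamma$ is needed: the preprint [OA] constructs an integral matrix, invertible over $\mathbb Q\Gamma$, with determinant less than $1$.

**Isomorphism.** Rudolph and Schmidt [RS] characterised the Bernoulli algebraic actions of $\mathbb Z^d$. For other groups, Lind–Schmidt [LS], Hayes [H2] and Li–Liu [LL] obtained Bernoulli and factor-of-Bernoulli results. These assume that the dominant term of $f$ precedes all its other terms in an invariant partial order on $\Gamma$. Lind and Schmidt ask whether $X_f$ is Bernoulli for every lopsided $f$. Li and Liu ask whether it is Bernoulli whenever it is expansive and $\Gamma$ is torsion-free.

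### New results

Write $h$ for Rokhlin entropy, recalled in §3. For a probability-preserving action $X$, the function $t\mapsto h(X\times B_t)-t$ is non-increasing. Define the *stable Rokhlin entropy* by
$$h^{\rm st}(X)=\lim_{t\to\infty}\bigl(h(X\times B_t)-t\bigr)\le h(X).$$
Call $\Gamma$ *Rokhlin-maximal* if $h(B_t)=t$ for all $t$. Sofic groups are Rokhlin-maximal. For any other group that is not Rokhlin-maximal, $h(B_t)$ is bounded in $t$ [S1], so $h^{\rm st}(X_2)=-\infty$. The hypothesis on $\Gamma$ in the next theorem is therefore necessary.

**Theorem A.** *Let $\Gamma$ be Rokhlin-maximal and let $f\in M_n(\mathbb Z\Gamma)$ be injective. Then*
$$h^{\rm st}(X_f,\mu_f)=\max_\nu h^{\rm st}(X_f,\nu)=\log\det f,$$
*where $\nu$ ranges over invariant probability measures. Moreover $h(X_f)\ge\log\det f\ge0$.*

For amenable groups $h^{\rm st}$ is the classical entropy, so Theorem A contains the formulas of [DS] and [LT]. For sofic groups $h^{\rm st}$ dominates sofic entropy, so the upper bound strengthens that of [H1].

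The next theorem replaces the entropy formula by an isomorphism and assumes nothing about the group.

**Theorem B.** *Let $\Gamma$ be any countably infinite group and let $f\in\mathbb Z\Gamma$. Then*
$$X_f\times B_t\cong B_{t+\log\det f}\tag{1}$$

1. *for every $t>0$, if $f$ is lopsided;*
2. *for all large $t$, if $f$ lies in the identity component of the unit group of $\ell^1(\Gamma,\mathbb R)$.*

One cannot always take $t=0$ in part 1. If $\gamma$ is central of order two, then $2+\gamma$ is lopsided, but $\gamma$ acts trivially on $X_{2+\gamma}\neq0$.

**Theorem C.** *Suppose $f\in\mathbb Z\Gamma$ has a convolution inverse in $\ell^2(\Gamma)$, as it does when $X_f$ is expansive. Then $X_f$ is a factor of a Bernoulli shift. If $\Gamma$ is amenable, then (1) holds for all $t>0$. If in addition the action is essentially free or $\Gamma$ is torsion-free, then $X_f\cong B_{\log\det f}$.*

**Corollary D.** *Let $f\in\mathbb Z\Gamma$ be lopsided.*

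1. *For every $\Gamma$ and every integer $N\ge2$, we have $X_{Nf}\cong B_{\log\det(Nf)}$.*
2. *If $\Gamma$ is Rokhlin-maximal and acts essentially freely on $X_f$, then $h(X_f)=\log\det f$.*

For example, both statements apply to $5-a-a^{-1}-b-b^{-1}$ over the free group $\langle a,b\rangle$, where no order condition can hold.

Thus Bowen's question has a positive answer after stabilisation, and without stabilisation for free lopsided actions, over all Rokhlin-maximal groups. The Lind–Schmidt question has a positive answer up to an arbitrarily small Bernoulli factor. The Li–Liu question has a positive answer for amenable groups.

I do not prove that $h=h^{\rm st}$ for every $X_f$, or that $t=0$ is allowed in Theorem B for torsion-free groups. I do not know whether a non-sofic Rokhlin-maximal group exists.

## 2. Sections, and the proof of Theorem C

We often use the following consequence of Fubini's theorem.

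**Splitting.** Let $\pi:Z\to Z'$ be a continuous homomorphism of compact metrizable abelian groups, with a measurable section $\sigma$ defined almost everywhere. Then $(y,\theta)\mapsto y+\sigma(\theta)$ is an isomorphism $\ker\pi\times Z'\to Z$ of Haar measure spaces. It is equivariant if $\pi$ and $\sigma$ are.

For example, multiplication by $N$ maps $X_{Nf}$ onto $X_f$ and has a coordinatewise section. This gives an equivariant Borel bijection
$$X_{Nf}\cong X_f\times\bigl(\{0,\dots,N-1\}^n\bigr)^\Gamma,\tag{2}$$
which identifies $(X_{Nf},\mu_{Nf})$ with $X_f\times B_{n\log N}$.

*Proof of Theorem C.* Let $\theta\in\mathbb T^\Gamma$ be Haar distributed, with lift $\tilde\theta\in[-\frac12,\frac12)^\Gamma$. The coordinates of $\tilde\theta$ are independent, bounded and centred. Since $f^{-1}\in\ell^2$, the series defining $f^{-1}\tilde\theta$ converges almost surely. (Such $\ell^2$ convolutions are used in [H2].) The map $\theta\mapsto f^{-1}\tilde\theta \bmod 1$ is an equivariant section of $f:\mathbb T^\Gamma\to\mathbb T^\Gamma$. Hence
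$$\mathbb T^\Gamma\cong X_f\times\mathbb T^\Gamma,\quad\text{with second coordinate }x\mapsto fx.\tag{3}$$
In particular $X_f$ is a factor of a Bernoulli shift.

Let $\Gamma$ be amenable. By Ornstein–Weiss [OW], essentially free factors of Bernoulli shifts are Bernoulli. This applies to $X_f\times B_t$ for $t>0$, and to $X_f$ if it is free. The element $f$ is injective, so the entropy of $X_f$ is $\log\det f$ by [LT].

If $\Gamma$ is torsion-free, every $\gamma\ne e$ acts on $X_f$ as a mixing transformation. So $X_f$ is either essentially free or a point, and a point is $B_0$. ∎

## 3. Proof of Theorem A

### 3.1 Rokhlin entropy

A *field* is an equivariant family $\xi=(\xi_\gamma)_{\gamma\in\Gamma}$ of random variables on a probability-preserving action. Let $\mathcal I$ be the σ-algebra of invariant sets. For fields or factors $\xi,\zeta$, put
$$h(\xi\mid\zeta)=\inf H(\alpha_e\mid\zeta,\mathcal I),$$
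the infimum being over countable-valued fields $\alpha$ such that $\xi$ is measurable with respect to $(\alpha,\zeta,\mathcal I)$. The Rokhlin entropy $h(X)$ is the case where $\xi$ is the whole system and $\zeta$ is trivial. Enlarging $\zeta$, or passing to an extension of the system, does not increase $h(\xi\mid\zeta)$.

Let $\Omega=[0,1]^\Gamma$ with product Lebesgue measure. We use three known facts.

* **(R1)** $h(\xi,\eta\mid\zeta)\le h(\eta\mid\zeta)+h(\xi\mid\eta,\zeta)$. (Alpeev–Seward; see [S2, §2].)
* **(R2)** If $X$ is essentially free, then $h(X)=h(X\mid\Omega)$, the latter computed in $X\times\Omega$. ([S2, Corollary 1.3].)
* **(R3)** In a system with factor $\Omega$, every finite-valued field $\iota$ satisfies $h(\iota\mid\Omega)\le H(\iota|_K)/|K|$ for finite nonempty $K\subset\Gamma$. ([S2, Theorem 1.5], applied to the factor generated by $\iota$ and $\Omega$.)

Finite products of copies of $\Omega$ are isomorphic to $\Omega$. We adjoin new independent copies as needed and write $\Omega$ for all of them together.

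### 3.2 The cost of a noisy observation

The first lemma adapts the Poisson functional representation of Li and El Gamal [LE]. We write $D(\cdot\|\cdot)$ for Kullback–Leibler divergence.

**Lemma 1.** *Let $x\mapsto\kappa_x$ be a probability kernel from an action $X$ to a standard Borel space, and let $Q$ be a probability measure on that space. Suppose $I=\mathbb E\,D(\kappa_x\|Q)<\infty$, and let $\varepsilon>0$. There is a field $o$ on $X\times\Omega$ such that, given $x$, the $o_\gamma$ are independent with laws $\kappa_{\gamma^{-1}x}$, and $h(o\mid\Omega)\le I+\varepsilon$.*

*Proof.* Use one copy of $\Omega$ to partition $\Gamma$ equivariantly into ordered blocks of size $k$ [KM, Proposition 7.4]. Use a second copy to give each block a rate-one Poisson process $T_1<T_2<\cdots$ with independent marks $Y_i$ of law $Q^{k}$.

Fix $x$ and a block. Let $P$ be the product of the $\kappa_{\gamma^{-1}x}$ over the block, and let $p=dP/dQ^k$. The points $(T_i/p(Y_i),Y_i)$ form a rate-one Poisson process with marks of law $P$. So if $J$ minimises $T_i/p(Y_i)$, then $Y_J$ has law $P$, and $T_J/p(Y_J)$ is an independent exponential variable of mean one. Define $o$ on the block to be $Y_J$.

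Given $(T_J,Y_J)$, the other points form a Poisson process with at most the original intensity. Thus $\mathbb E[J\mid T_J,Y_J]\le1+T_J$, and so $\mathbb E[J\mid Y_J]\le1+p(Y_J)$. Consequently
$$\mathbb E\log J\le\int\log(1+p)\,dP\le D(P\|Q^k)+1.$$
For $\delta>0$, Gibbs' inequality gives $H(J)\le(1+\delta)\mathbb E\log J+\log\sum_{j\ge1}j^{-1-\delta}$.

Write $J$ at the first site of each block and $0$ elsewhere. Together with $\Omega$, this field determines $o$. Hence
$$h(o\mid\Omega)\le\frac1k\Bigl((1+\delta)(kI+1)+\log\sum_jj^{-1-\delta}\Bigr).$$
Take $\delta$ small and then $k$ large. ∎

Call an $\mathbb R^n$-valued field *white* if its real coordinates are centred and orthonormal. A bounded equivariant real operator on $\ell^2(\Gamma)^n$ acts, by $L^2$-convergent series, on any centred field with bounded covariance operator. This action respects composition.

The next proof uses the incremental Gaussian channel of [GSV].

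**Lemma 2.** *Let $\xi$ be a white field on $X$, let $A$ be such an operator, and let $\varepsilon>0$. On $X\times\Omega$ there is an i.i.d. standard Gaussian field $g$, independent of $X$, with*
$$h(A\xi+g\mid\Omega)\le\tfrac12\operatorname{Tr}\log(1+A^*A)+\varepsilon.$$

*Proof.* Put $C=AA^*$ and fix an integer $l$. We construct $w_j=l^{-1/2}A\xi+g_j$ for $j=1,\dots,l$. Each $g_j$ will be i.i.d. standard Gaussian and independent of everything constructed before it.

Suppose $w_1,\dots,w_j$ are given, where $0\le j<l$. Put $t=j/l$ and
$$p_j=C(1+tC)^{-1}l^{-1/2}\sum_{i\le j}w_i.$$
The field $A\xi-p_j$ has covariance
$$C(1+tC)^{-2}+tC^2(1+tC)^{-2}=C(1+tC)^{-1}.$$
Apply Lemma 1 to the system built so far, with $Q=N(0,I_n)$ and the kernel $N(l^{-1/2}(A\xi-p_j)_e,I_n)$. The mean divergence is $\frac1{2l}\operatorname{Tr}C(1+tC)^{-1}$. Add $l^{-1/2}p_j$ to the resulting field to obtain $w_{j+1}$.

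By (R1), with the errors in Lemma 1 chosen small,
$$h(w_1,\dots,w_l\mid\Omega)\le\frac1{2l}\sum_{j=0}^{l-1}\operatorname{Tr}C\bigl(1+\tfrac jlC\bigr)^{-1}+\frac\varepsilon2 .$$
The Riemann sum tends to $\frac12\operatorname{Tr}\log(1+C)=\frac12\operatorname{Tr}\log(1+A^*A)$. Finally, $l^{-1/2}\sum w_j=A\xi+g$ with $g=l^{-1/2}\sum g_j$. ∎

### 3.3 The upper bound

Put $c_0=\sqrt{2\pi\exp(1)}$. For a standard real Gaussian $g$ and $a>0$, let $d(a)$ be the divergence of $ag \bmod 1$ from Haar measure. Let $\varphi(a)=H(\lfloor ag\rfloor\mid ag\bmod1)$. The chain rule for differential entropy gives
$$\varphi(a)-d(a)=\log(c_0a).\tag{4}$$
Also $\varphi(a)\to0$ as $a\to0$, and $d(a)\to0$ as $a\to\infty$.

Let $\nu$ be an invariant measure on $X_f$, let $N\ge2$, and put $F=Nf$. By (2), the free action $(X_f,\nu)\times B_{n\log N}$ is realised by a random point $x\in X_F$. Fix $a,b,\varepsilon>0$. We reveal $x$ in three steps.

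1. Lemma 1, with $Q$ Haar measure, gives a field $y=x+a\xi\bmod1$ with $h(y\mid\Omega)\le nd(a)+\varepsilon$. Here $\xi$ is i.i.d. standard Gaussian. It is obtained from $y-x$ by sampling its conditional law with a new copy of $\Omega$.
2. Lemma 2 gives $w=aF\xi+bg$ with $h(w\mid\Omega)\le\frac12\operatorname{Tr}\log(1+a^2b^{-2}F^*F)+\varepsilon$.
3. Since $Fx=0$, we have $bg=w-Fy\bmod1$. Therefore $h(g\mid y,w,\Omega)\le n\varphi(b)$.

The fields $w$ and $g$ determine $F\xi$. Since $F$ is injective, they determine $\xi=\lim_{\delta\to0}(F^*F+\delta)^{-1}F^*F\xi$, the limit being in $L^2$. Together with $y$ they determine $x$. By (R1), (R2) and (4),
$$h\bigl((X_f,\nu)\times B_{n\log N}\bigr)-n\log N\le n\varphi(a)+nd(b)+\tfrac12\operatorname{Tr}\log\Bigl(\frac{b^2}{a^2N^2}+f^*f\Bigr).$$
Let $N\to\infty$, then $a\to0$ and $b\to\infty$. This gives $h^{\rm st}(X_f,\nu)\le\log\det f$.

If $\Gamma$ is Rokhlin-maximal, the point mass at $0$ has stable entropy $0$. Hence $\log\det f\ge0$. In particular $\log\lambda$ is $\varrho_f$-integrable.

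### 3.4 The lower bound

By (2), it suffices to prove $h(X_F)\ge\log\det F$ for every injective $F\in M_n(\mathbb Z\Gamma)$. We may assume $h(X_F)<\infty$. Since the group von Neumann algebra is finite, $F^*$ is also injective. Put
$$A_\delta=(F^*F+\delta)^{-1}F^*.$$
Then $FA_\delta\to1$ and $A_\delta F\to1$ strongly as $\delta\to0$, and both operators are self-adjoint.

**Step 1: approximating Haar measure.** A *lazy step* takes the values $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Let $z^L$ be the $\mathbb Z^n$-valued field whose real coordinates are independent sums of $L$ lazy steps.

*Claim. Given a weak\* neighbourhood $\mathcal U$ of $\mu_F$, the law of $A_\delta z^L\bmod1$ lies in $\mathcal U$ if $L$ is large and then $\delta$ is small.*

We compute Fourier coefficients, as in [H2]. A character of $(\mathbb T^n)^\Gamma$ is a finitely supported integer vector $\chi$. It annihilates $X_F$ exactly when $\chi=F^*\psi$ for another such vector $\psi$. Put $u_\delta=A_\delta^*\chi$. The Fourier coefficient at $\chi$ is
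$$\prod_v\cos^{2L}(\pi u_\delta(v)).$$
If $\chi=F^*\psi$, then $u_\delta\to\psi$ in $\ell^2$, and the coefficient tends to $1$.

Otherwise, for small $\delta$, the $\ell^2$-distance from $u_\delta$ to the integer vectors is at least some $c_\chi>0$. Indeed, suppose $u_\delta-\psi_\delta\to0$ along a sequence, with $\psi_\delta$ integral. Since $F^*u_\delta\to\chi$, the integer vectors $F^*\psi_\delta$ eventually equal $\chi$, a contradiction. The coefficient is therefore at most $\exp(-\pi^2Lc_\chi^2)$. This proves the claim.

**Step 2: semicontinuity.** Fix $\varepsilon>0$. Choose $0<\eta\le1$ so that $\eta$ times the largest absolute row sum of $F$ is at most $\frac14$. Partition $\mathbb T^n$ into finitely many boxes of side at most $\eta$, whose boundaries are null for the marginal of $\mu_F$. Let $\hat x_\gamma$ be the centre of the box containing $x_\gamma$.

By the definition of $h(X_F)$ and martingale convergence, there are finite-valued fields $\alpha,\iota$ on $X_F$, with $\iota$ invariant, and finite sets $K,K'\subset\Gamma$, such that
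$$H(\alpha_e\mid\iota_e)<h(X_F)+\varepsilon,\qquad H(\hat x_e\mid\alpha|_{K'},\iota_e)<\varepsilon,\qquad H(\iota|_K)<\varepsilon|K|.$$
Approximate $\alpha_e$ and $\iota_e$ by functions on $(\mathbb T^n)^\Gamma$ whose level sets have $\mu_F$-null boundaries. The field $\iota$ need no longer be invariant, but the three inequalities persist. They then hold for all invariant measures in some neighbourhood $\mathcal U$ of $\mu_F$. By (R1) and (R3), any field $x$ with law in $\mathcal U$ satisfies
$$h(\hat x\mid\Omega)\le h(X_F)+3\varepsilon.\tag{5}$$

**Step 3: encoding a Bernoulli shift.** Fix $b>0$ and $l\ge1$. Put $z=z^l$ and $\sigma^2=l/2$. The asymptotic formula for the entropy of a binomial distribution gives $H(z_e)=n\log(c_0\sigma)+o(1)$ as $l\to\infty$.

Choose $L>l$ and $\delta$ as in Step 1. Let $z'$ be a copy of $z^{L-l}$ that is a function of an independent $\Omega$. Then $x=A_\delta(z+z')\bmod1$ satisfies (5).

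The singular values of $A_\delta$ are $\lambda/(\lambda^2+\delta)\le1/\lambda$. So Lemma 2, applied to the white field $z/\sigma$, gives $w=A_\delta z+bg$ with
$$h(w\mid\Omega)\le\tfrac12\int\log\Bigl(1+\frac{\sigma^2}{b^2\lambda^2}\Bigr)d\varrho_F(\lambda)+\varepsilon.$$

Write $x=\hat x+r\bmod 1$ with $\|r\|_\infty\le\eta$, and put $v=A_\delta z-r$. Then $v=\hat x-A_\delta z'\bmod1$ and $w-v=bg+r$. Thus $v$ is determined by $\hat x$, $w$, $\Omega$ and the integer field $\lfloor bg+r\rfloor$.

Add an independent uniform variable on $[0,1)$ to one real coordinate of this integer field. The sum has $L^2$-norm at most $b+2$, and its differential entropy is the Shannon entropy of that coordinate. Gaussians maximise differential entropy for a given second moment, so
$$h(v\mid\hat x,w,\Omega)\le n\log(c_0(b+2)).$$

Finally, $Fv=FA_\delta z-Fr$ and $\|Fr\|_\infty\le\frac14$. So rounding $(Fv)_e$ gives $z_e$ with probability tending to $1$ as $\delta\to0$. By Fano's inequality, $h(z\mid v)\le\varepsilon$ for small $\delta$.

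Rokhlin-maximality and (R2) give $h(z\mid\Omega)=H(z_e)$. Add the four estimates using (R1), and let $\varepsilon\to0$:
$$H(z_e)-n\log(c_0\sigma)\le h(X_F)+\tfrac12\int\log\Bigl(\frac{b^2}{\sigma^2}+\frac1{\lambda^2}\Bigr)d\varrho_F+n\log\Bigl(1+\frac2b\Bigr).$$
Let $l\to\infty$, using the integrability of $\log\lambda$, and then let $b\to\infty$. We obtain $h(X_F)\ge\log\det F$. This proves Theorem A. ∎

## 4. Tools for Theorem B

The plan is to perform Gaussian elimination on $f$ in a random order. If the pivots were integers, their digits would give an independent generator. We force block pivots to be rational with integer determinant by a small real perturbation of $f$. We then realise this perturbation by an auxiliary compact group of small entropy.

### 4.1 Random structures

In §§4–5, all partitions, orders and matrices on $\Gamma$ depend measurably and equivariantly on $\omega\in\Omega$. We use the following standard facts.

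* A graph of bounded degree has a proper colouring with finitely many colours [KST].
* A partition into infinite classes has a refinement into classes of any prescribed finite size [KM, Proposition 7.4].
* The full group of $\Gamma\curvearrowright\Omega$ contains an ergodic transformation $T$ [Ke, Theorem 3.5].

The orbits of $T$ partition $\Gamma$ into copies of $\mathbb Z$, which we call *lines*. By recurrence, an equivariant subset meets each line in an empty or infinite set. The labels $\omega_\gamma$ totally order $\Gamma$ and can be used to break ties.

Give a random real $\Gamma\times\Gamma$ matrix $M$ the norm $\|M\|$ equal to the essential supremum of its absolute row and column sums. Let $\mathcal A$ be the closure of the finite-norm matrices with boundedly many nonzero entries in each row and column. This is a Banach algebra containing $\ell^1(\Gamma)$. By mass transport, $\tau(M)=\mathbb EM_{ee}$ is a trace on $\mathcal A$. From now on, absolute values and inequalities of matrices are entrywise.

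Call a random object *linewise* if it can be produced by attaching new i.i.d. labels to $\Gamma$ and applying, on each line, an equivariant rule that uses only $\omega$ and the new labels on that line. Its restriction to the line through $e$ defines an extension of $(\Omega,T)$. Its *rate* is the Kolmogorov–Sinai entropy of this extension relative to $\Omega$.

**Lemma 3.** *The $\Gamma$-extension of $\Omega$ defined by a linewise object of finite rate $s$ is isomorphic over $\Omega$ to $\Omega\times B_s$.*

*Proof.* We use the following theorem of Thouvenot's relative theory [Th]; see also [Ki]. Let $T$ be ergodic. If an extension of $(\Omega,T)$ has relative entropy $s$ and is a factor, over $\Omega$, of the product of $(\Omega,T)$ with a Bernoulli shift, then it is isomorphic over $\Omega$ to the product with a Bernoulli shift of entropy $s$.

Apply this isomorphism on every line. The lines are independent given $\omega$, so the result is the required $\Gamma$-isomorphism. (This transfer goes back to Stepin; compare [B2].) ∎

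### 4.2 Tiles and triangular maps

A *polyhedral set* is a finite union of half-open parallelepipeds. The next lemma is a rational case of the common fundamental domain construction of Han and Wang [HW].

**Lemma 4.** *Let $S\in M_k(\mathbb Q)$ have determinant $d\in\{1,2,\dots\}$. There are disjoint polyhedral fundamental domains $P_{S,1},\dots,P_{S,d}$ for $S^{-1}\mathbb Z^k$ whose union $P_S$ is a fundamental domain for $\mathbb Z^k$.*

*Proof.* Let $\Lambda_+$ and $\Lambda_-$ be the sum and the intersection of the two lattices. Then $\Lambda_+/\Lambda_-=V\oplus V'$, where $V=\mathbb Z^k/\Lambda_-$, $V'=S^{-1}\mathbb Z^k/\Lambda_-$, and $|V'|=d|V|$.

The graph of a $d$-to-one map $V'\to V$ is a transversal for the subgroup $V$. It is also a disjoint union of $d$ transversals for $V'$. Lift it to $\Lambda_+$ and add a fundamental parallelepiped of $\Lambda_+$. ∎

Consider a finite list of pairs $(S,P)$, with $S\in GL_k(\mathbb R)$ and $P$ polyhedral, such that $u\mapsto Su\bmod1$ is a bijection $P\to\mathbb T^k$. Each inverse $\rho$ is bounded, and is affine on each of finitely many polyhedra. So there is a constant $\Lambda$, depending only on the list, with
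$$\int_{\mathbb T^k}|\rho(\theta+\delta)-\rho(\theta)|_\infty\,d\theta\le\Lambda|\delta|_\infty\qquad(\delta\in\mathbb R^k).\tag{6}$$

**Lemma 5.** *Partition a countable set into blocks of size $k$. Suppose the blocks are totally ordered and divided into finitely many order intervals. Let $M$ be a block lower triangular real matrix with bounded absolute row sums. Suppose that:*

* *each pair $(M_{bb},P_b)$ belongs to the list;*
* *in each row, the entries in other blocks of the same interval have absolute sum at most $1/(2k\Lambda)$.*

*Then for every real vector $c$, the map $u\mapsto\theta=Mu+c\bmod1$ is a measure isomorphism from $\prod_bP_b$, with the product of uniform measures, onto $\prod_b\mathbb T^k$.*

*Proof.* Given $u_{<b}$, the variable $\theta_b$ is Haar distributed. Also $\theta_{<b}$ is a function of $u_{<b}$. Apply these two facts to the elements of a finite set of blocks in decreasing order. It follows that $\theta$ is Haar distributed, and that $\theta_{\ge b}$ is independent of $u_{<b}$.

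Let $u'$ be a conditionally independent copy of $u$ given $\theta$. The law of $u_{<b}$ given $\theta$ depends only on $\theta_{<b}$. Hence $\theta_b$ is independent of $(u_{<b},u'_{<b})$. With $\rho_b$ the inverse associated with $(M_{bb},P_b)$, we have
$$u_b=\rho_b\Bigl(\theta_b-c_b-\sum_{b'<b}M_{bb'}u_{b'}\Bigr),$$
and the same equation holds for $u'$. So by (6), the bounded numbers $q_b=\mathbb E|u_b-u_b'|_\infty$ satisfy
$$q_b\le\Lambda\sum_{b'<b}\ \sum_{v\in b,\,w\in b'}|M_{vw}|\,q_{b'}.$$

If $q$ vanishes before an interval, its supremum on that interval is at most half of itself, so it vanishes there too. By induction $u=u'$ almost surely. Thus $u$ is a measurable function of $\theta$. ∎

Reversing the order gives the same statement for upper triangular matrices.

### 4.3 Pivots

Fix a partition of $\Gamma$ into blocks of size $k$, and a total order on the blocks. Let $0\le\bar R\in\mathcal A$ with $\|\bar R\|<m$, and put $G=(m-\bar R)^{-1}$. The next lemma is the classical triangular factorisation, written in terms of paths.

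**Lemma 6.** *Let $F=m-R$ with $|R|\le\bar R$. There are a block lower unitriangular $L$, a block upper unitriangular $U$, and a block diagonal $D$, such that $FU$ is lower triangular and $LF$ is upper triangular, both with diagonal $D$. They satisfy $\det D_b>0$ and*
$$F^{-1}=UD^{-1}L,\qquad |L|,|U|\le mG,\qquad|D^{-1}|\le G,\qquad|LF|,|FU|\le2m^2G.$$
*For a second such matrix $F'$, with factors $L',D',U'$,*
$$D'_b-D_b=\bigl(L(F'-F)U'\bigr)_{bb}.\tag{7}$$

*Proof.* The weight of a path is the product of the entries of $R/m$ along it. Define:

* $U_{vw}$ as the total weight of paths from $v$ to $w$ whose vertices, except the last, lie in blocks before that of $w$;
* $L_{vw}$ as the total weight of paths from $v$ to $w$ whose vertices, except the first, lie in blocks before that of $v$;
* $D_b=m(1-W_b)$, where $W_b$ sums the paths of positive length from $b$ to $b$ whose interior vertices lie in earlier blocks.

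Paths of length zero are included in $L$ and $U$. All these sums are dominated by $\sum_i(\bar R/m)^i=mG$.

Splitting off the first or last step gives the assertions about $FU$ and $LF$. The matrix $mD_b^{-1}$ sums the paths from $b$ to $b$ that stay in blocks $\le b$. Cutting a path at its first and last visits to its largest block gives $F^{-1}=UD^{-1}L$. The bounds follow, using $\bar RG=G\bar R\le mG$.

Replacing $R$ by $sR$, $0\le s\le1$, shows by continuity that $\det D_b>0$. Finally $(L\,F'U')_{bb}=D_b'$ and $(LF\,U')_{bb}=D_b$ by triangularity, which gives (7). ∎

We call the matrices $D_b$ the *pivots* of $F$.

## 5. Proof of Theorem B, part 1

By Theorem C we may assume that $\Gamma$ is nonamenable. Multiplying $f$ on the left by a signed group element, we may write $f=m-r$, with $r_e=0$ and $\|r\|\le m-1$. The case $r=0$ is trivial, so assume $r\ne0$. Fix $t>0$.

### Step 1. Blocks and clusters

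The element $G_0=(m-|r|)^{-1}\in\ell^1(\Gamma)$ is nonnegative and has norm at most $1$. Since $r\ne0$, we have $G_0(e)<1$. Choose $0<\zeta\le1/(64m^3)$ such that
$$\lambda:=(G_0(e)+\zeta)^{-1}>1.$$
Choose a finite symmetric set $K\ni e$ with $\sum_{s\notin K}G_0(s)\le\zeta/2$.

Choose an integer $N$ with $3(\log2)/N<t/2$. Put $n_j=N2^{\lfloor j/2\rfloor}$, so that $\sum_{j\ge1}1/n_j=3/N$. Then take $j_0$ so large that, with $k=j_0^2$,
$$\lambda^k\ge2^{j_0},\qquad16m^2k\sum_{j>j_0}2^{-j}n_j\le\min\Bigl(\frac\zeta{8m},\frac t4\Bigr).\tag{8}$$

Colour $\Gamma$ with finitely many colours, so that distinct sites $v,w$ with $w\in vK$ have different colours. Partition each colour class on each line into *blocks* of size $k$, ordered internally by $\omega$.

Give the blocks finitely many *types*, so that for every block $b$, the blocks meeting $bK$ have pairwise different types. This is possible because the relevant graph has bounded degree.

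Construct increasingly coarse partitions $\mathcal Q_1,\mathcal Q_2,\dots$ of $\Gamma$ into *clusters*. Each cluster of level $j$ is a union of $n_j$ blocks of one type on one line. Let $\mathbf 1_j$ be the $0$–$1$ matrix of the relation "in the same cluster of level $j$". Its norm is $kn_j$. Put
$$\bar\Delta=16m^2\sum_{j>j_0}2^{-j}\mathbf 1_j,\qquad\bar R=|r|+(m+|r|)\bar\Delta,\qquad G=(m-\bar R)^{-1}.$$

By (8), $\|\bar R-|r|\|\le\zeta/4$, so $\|\bar R\|<m$ and $\|G-G_0\|\le\zeta/2$. Hence $\|G\|\le2$, and row $v$ and column $v$ of $G$ each have mass at most $\zeta$ outside $vK$.

Lemma 6 applies to $F=f(1+\Delta)$ whenever $|\Delta|\le\bar\Delta$, for any order of the blocks. Its pivots satisfy
$$\|D\|\le4m^2,\qquad\|D^{-1}\|\le G_0(e)+\zeta=\lambda^{-1},\qquad\det D_b\ge\lambda^k.\tag{9}$$

### Step 2. Target pivots and the order

Consider a real $k\times k$ matrix of norm at most $4m^2$ and determinant at least $\lambda^k$. Multiplying its first row by a factor in $[1,1+\lambda^{-k}]$ makes its determinant an integer. This changes its entries by at most $4m^22^{-j_0}$. Rational matrices are dense among the matrices of a given positive integer determinant.

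By compactness, there is a finite set $\mathcal S$ of rational matrices with positive integer determinants such that each matrix just considered is entrywise within $8m^22^{-j_0}$ of a member of $\mathcal S$.

Apply Lemma 4 to each $S\in\mathcal S$. Let $\Lambda$ be the constant in (6) for the list of all pairs $(I_k,P_S)$ and $(S,P_{S,i})$.

Since $G\in\mathcal A$, it is close in norm to a matrix supported on a graph of bounded degree. So we can colour the blocks with finitely many new colours such that, for every $v$,
$$2m^2\sum_wG_{vw}\le\frac1{2k\Lambda},\tag{10}$$
where $w$ ranges over the other blocks with the same new colour as the block of $v$.

Order the blocks first by new colour and then by $\omega$. This order is fixed from now on. For each block $b$, choose $S_b\in\mathcal S$ entrywise within $8m^22^{-j_0}$ of the pivot of $f$ at $b$.

### Step 3. Reaching the targets exactly

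Given integer $k\times k$ matrices $c_{j,b}$, define a matrix $C_j$ as follows. Its $(b',b)$ block is $c_{j,b}$ if $b'$ and $b$ lie in the same cluster of level $j$, and is $0$ otherwise. Put
$$\Delta_J=\sum_{j\le J}2^{-j}C_j,\qquad\Delta=\lim_{J\to\infty}\Delta_J.$$

**Lemma 7.** *One can choose $c_{j,b}=0$ for $j\le j_0$, and $|c_{j,b}|\le16m^2$ for $j>j_0$, so that the pivots of $F=f(1+\Delta)$ are exactly the $S_b$.*

*Proof.* Let $\epsilon_j$ be the supremum of the entrywise differences between the $S_b$ and the pivots of $f(1+\Delta_j)$. We arrange inductively that $\epsilon_j\le8m^22^{-j}$. This holds for $j=j_0$.

Let $L,D$ belong to $F_{j-1}=f(1+\Delta_{j-1})$. Define $c_{j,b}$ by rounding the entries of $2^jD_b^{-1}(S_b-D_b)$ toward zero. By (9), the entries of $E=2^{-j}C_j$ have absolute value at most $\epsilon_{j-1}$. In particular $|c_{j,b}|\le16m^2$, so $|\Delta_j|\le\bar\Delta$.

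Write $E=E^0+E^1$, where $E^0$ is the block diagonal part. Let $D',U'$ belong to $F_{j-1}+fE$. By (7) and triangularity,
$$D_b'-D_b=D_bE_b^0+(LF_{j-1}E^1U')_{bb}-(Lf\Delta_{j-1}EU')_{bb}.$$

The first term differs entrywise from $S_b-D_b$ by at most $4m^22^{-j}$.

For the second term, let $v,v'\in b$. If $w\in vK$ and $w'\in v'K$, then $E^1_{ww'}=0$, because distinct blocks meeting $bK$ have different types. So the sum of $G_{vw}G_{w'v'}$ over the pairs with $E^1_{ww'}\neq0$ is at most $4\zeta$. By Lemma 6, the entries of the second term are at most $8m^3\zeta\,\epsilon_{j-1}$ in absolute value.

The entries of the third term are bounded by
$$\|L\|\,\|f\|\,\|\bar\Delta\|\,\|U'\|\,\epsilon_{j-1}\le8m^3\zeta\,\epsilon_{j-1}.$$

Therefore $\epsilon_j\le4m^22^{-j}+\frac14\epsilon_{j-1}\le8m^22^{-j}$. Passing to the limit using (7) proves the lemma. ∎

Let $b(e)$ be the block containing $e$. We claim that
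$$\frac1k\,\mathbb E\log\det S_{b(e)}=\log\det f+\tau\log(1+\Delta),\tag{11}$$
where the last logarithm is given by its power series.

To see this, apply Lemma 6 to $F_s=(m-sr)(1+s\Delta)$ for $0\le s\le1$. This is allowed because $|m-F_s|\le\bar R$. By (7), mass transport and the trace property,
$$\frac d{ds}\,\frac1k\mathbb E\log\det D_{b(e)}=\tau(D^{-1}L\dot F_sU)=\tau(F_s^{-1}\dot F_s).$$
The right side equals $-\tau((m-sr)^{-1}r)+\tau((1+s\Delta)^{-1}\Delta)$. Integrate, and use the standard identity $\log\det f=\log m+\tau\log(1-r/m)$ [FK]. This gives (11).

### Step 4. Realising $1+\Delta$ by a homomorphism

For a cluster $Q$ of level $j$ and $i\ge j$, let $Q_i$ be the cluster of level $i$ containing it. Define $Q_i(b)$ similarly for a block $b$.

For each $\omega$, let $Z$ be the compact group of pairs $(x,y)$, with $x\in\mathbb T^\Gamma$ and $y_Q\in\mathbb T^k$ for every cluster $Q$, that satisfy
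$$2y_Q=y_{Q_{j+1}}+\sum_{b\subset Q}c_{j,b}\,x_b\qquad(Q\in\mathcal Q_j).$$
Clusters of different levels are regarded as distinct. Define
$$\pi:Z\to\mathbb T^\Gamma,\qquad\pi(x,y)_b=x_b+y_{Q_1(b)},$$
and put $Y=\ker\pi$. These groups are products over the lines.

Given a bounded $\tilde x\in\mathbb R^\Gamma$ and digits $a_Q\in\{0,1\}^k$, define $[\tilde x,a]\in Z$ by $x=\tilde x\bmod1$ and
$$y_Q=\sum_{i\ge j}2^{j-i-1}\Bigl(a_{Q_i}+\sum_{b\subset Q_i}c_{i,b}\,\tilde x_b\Bigr)\bmod1\qquad(Q\in\mathcal Q_j).$$
The series converges because $n_i\le N2^{i/2}$. Put $\hat a_b=\sum_i2^{-i}a_{Q_i(b)}$. Then
$$\pi[\tilde x,a]=(1+\Delta)\tilde x+\hat a\bmod1.\tag{12}$$

The kernel of the projection $(x,y)\mapsto x$ is given by the equations $2y_Q=y_{Q_{j+1}}$. By binary expansion, $a\mapsto[0,a]$ identifies independent uniform digits with Haar measure on this kernel. Splitting now gives the following.

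$(*)$ *For any bounded measurable choice of lifts $x\mapsto\tilde x$, the map $(x,a)\mapsto[\tilde x,a]$ is a measure isomorphism onto $Z$.*

By (12), $\pi$ has the section $\theta\mapsto[(1+\Delta)^{-1}\tilde\theta,0]$, where $\tilde\theta\in[0,1)^\Gamma$ is the lift of $\theta$. This section acts line by line. So splitting and $(*)$ show that a Haar-random point of $Y$ is linewise.

**Lemma 8.** *The rate of $Y$ is $s=\frac3N\log2+\tau\log(1+\Delta)$. In particular $0\le s<t$.*

*Proof.* Write $s_Y$ for the rate. All entropies in this proof are $T$-entropies relative to $\Omega$.

For $J>j_0$, define $Y_J$, $[\tilde x,a]_J$ and $\hat a^J$ as above, using only clusters of level at most $J$ and setting $y=0$ at level $J+1$. Then $Y_J$ is a product of finite groups, one for each $Q\in\mathcal Q_J$. The order of such a group is the absolute determinant of its defining integer system. Eliminating $y$ shows that this is
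$$2^{k\,\#Q}\det\bigl((1+\Delta_J)|_Q\bigr),$$
where $\#Q$ counts the clusters of level at most $J$ inside $Q$. So the rate of $Y_J$ is
$$s_J=\log2\sum_{j\le J}\frac1{n_j}+\tau\log(1+\Delta_J),$$
and $s_J\to s$.

For an integer field $z$ with $|z|\le5$ and digits $a$, put
$$\tilde x=(1+\Delta)^{-1}(z-\hat a),\qquad\tilde x_J=(1+\Delta_J)^{-1}(z-\hat a^J).$$
Then $[\tilde x,a]\in Y$ and $[\tilde x_J,a]_J\in Y_J$. Moreover $\|\tilde x-\tilde x_J\|_\infty\le\delta_J$, for constants $\delta_J\to0$.

Let $p$ be a Haar-random point of one of the groups $Y$, $Y_J$. By averaging, choose $\alpha\in[0,1)$ so that its coordinate $x_e$ lies within $\delta_J$ of $\alpha\bmod1$ with probability at most $2\delta_J$. Lift $x$ to $[\alpha,\alpha+1)^\Gamma$. The point and its lift determine the digits $a$, if we exclude binary expansions ending in ones. They then determine $z$ through (12), and $|z|\le5$.

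Let $p'$ be the point of the other group with the same data $(z,a)$. Digits above level $J$ are discarded or set to zero, as appropriate. Let $\tilde x'$ be the associated lift. For large $J$, the field $\lfloor\tilde x'-\alpha\rfloor$ takes values in $\{-1,0,1\}$ and is nonzero at $e$ with probability at most $2\delta_J$. Its entropy is therefore $o(1)$.

This field and $p'$ determine $\tilde x'$, hence the digits up to level $J$, and hence $z$. The discarded digits, if any, have entropy at most $\log2\sum_{j>J}1/n_j=o(1)$. So the entropy of $p$ is at most that of $p'$ plus $o(1)$.

Taking $p\in Y$ gives $s_Y\le s_J+o(1)$, by counting. In particular $s_Y<\infty$.

Now take $p\in Y_J$, and let $p''$ be Haar in $Y$ and independent of $p'$ given $\omega$. The pair $(p',p'')$ is equivalent to $(p'+p'',p'')$, whose members are both Haar. So the entropy of $p'$ plus $s_Y$ is at most $2s_Y$. This gives $s_J\le s_Y+o(1)$.

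Thus $s_Y=s$. Finally $|\tau\log(1+\Delta)|\le2\|\bar\Delta\|\le t/2$, so $s<t$. ∎

### Step 5. The isomorphism

Regard $Z$ as a bundle over $\Omega$ with fibrewise Haar measure. The map $f\circ\pi$ makes it an extension of the Bernoulli shift $W=\Omega\times\mathbb T^\Gamma$. We describe this extension in two ways.

*First description.* Splitting $\pi$ and then using (3) identifies it with $Y\times X_f\times\mathbb T^\Gamma$. By Lemmas 3 and 8,
$$Z\cong X_f\times B_s\times W\quad\text{over }W.\tag{13}$$

*Second description.* Let $U$ belong to $F=f(1+\Delta)$. By Lemma 6 and (10), both $U$ and $FU$ satisfy the smallness hypothesis of Lemma 5.

Let $u$ be uniform in $\prod_bP_{S_b}$. By the upper triangular form of Lemma 5, $u\mapsto Uu\bmod1$ is a measure isomorphism onto $\mathbb T^\Gamma$. By $(*)$, the map $(u,a)\mapsto[Uu,a]$ is a measure isomorphism onto $Z$. By (12),
$$\theta:=f\pi[Uu,a]=FUu+f\hat a\bmod1.$$

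Define $i_b\in\{1,\dots,\det S_b\}$ by $u_b\in P_{S_b,i_b}$. Given $\omega$, the $i_b$ and the $a_Q$ are independent and uniform. Given $(\omega,i,a)$, the vector $u$ is uniform in $\prod_bP_{S_b,i_b}$.

By Lemma 7, $FU$ is lower triangular with diagonal blocks $S_b$. So Lemma 5 shows that, given $(\omega,i,a)$, the map $u\mapsto\theta$ is a measure isomorphism onto $\mathbb T^\Gamma$. Consequently $(\omega,i,a,\theta)$ are coordinates on $Z$, and $\theta$ is independent of $(\omega,i,a)$. All these maps are jointly measurable and equivariant.

The object $(i,a)$ is linewise. By (11), its rate is
$$\frac1k\mathbb E\log\det S_{b(e)}+\frac3N\log2=\log\det f+s.$$
Lemma 3 now gives
$$Z\cong B_{s+\log\det f}\times W\quad\text{over }W.\tag{14}$$

Together, (13) and (14) give a measurable family of measure isomorphisms
$$\Phi_w:X_f\times B_s\to B_{s+\log\det f}\qquad(w\in W),$$
satisfying $\Phi_{\gamma w}(\gamma\xi)=\gamma\Phi_w(\xi)$.

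Bowen [B3] proved that all nontrivial Bernoulli shifts over a nonamenable group factor onto one another. Choose a factor map $q:B_{t-s}\to W$. Then $(\xi,\beta)\mapsto(\Phi_{q(\beta)}(\xi),\beta)$ is an isomorphism
$$X_f\times B_s\times B_{t-s}\cong B_{s+\log\det f}\times B_{t-s}.$$
This is (1). ∎

## 6. Theorem B, part 2, and Corollary D

*Proof of Theorem B, part 2.* Write $\ell(f)=\log\det f$. This function is additive on products of $\ell^1$-units. Call an $\ell^1$-unit $f\in\mathbb Z\Gamma$ *good* if (1) holds for all large $t$.

Let $f,g\in\mathbb Z\Gamma$ with $f$ an $\ell^1$-unit. Then $f:X_{gf}\to X_g$ has kernel $X_f$ and the everywhere-defined equivariant section $\theta\mapsto f^{-1}\tilde\theta\bmod1$. Hence $X_{gf}\cong X_g\times X_f$.

Suppose that $f_1,f_2,g\in\mathbb Z\Gamma$ are $\ell^1$-units, that $f_1$ is good, and that $gf_1$ and $gf_2$ are lopsided. By part 1, for large $t$,
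$$X_{f_2}\times B_{t+\ell(gf_1)}\cong X_{f_2}\times X_{gf_1}\times B_t\cong X_{f_1}\times X_{gf_2}\times B_t\cong B_{t+\ell(gf_1)+\ell(f_2)}.$$
So $f_2$ is good.

Now let $f$ be joined to $1$ by a path of units. Subdividing and approximating the path gives $\ell^1$-units $1=f_0,f_1,\dots,f_l=f$ and $g_0,\dots,g_{l-1}$, all in $\mathbb Q\Gamma$, with
$$\|g_jf_j-1\|_1<1,\qquad\|g_jf_{j+1}-1\|_1<1.$$
Any element within $\ell^1$-distance less than $1$ of the identity satisfies the lopsidedness inequality.

Let $N$ be a common denominator of all the $f_j$ and $g_j$. The element $Nf_0=N$ is good, so by induction $Nf$ is good. By (2), $f$ is good. ∎

*Proof of Corollary D.* Part 1 follows from (2) and Theorem B with $t=\log N$.

For part 2, (R2) holds with any Bernoulli shift in place of $\Omega$ [S2, Corollary 1.3]. So for every $t>0$,
$$h(X_f)=h(X_f\times B_t\mid B_t)\le h(B_{t+\log\det f})\le t+\log\det f.$$
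Theorem A gives the reverse inequality $h(X_f)\ge\log\det f$. ∎
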